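# A Gaussian-to-stable transition for the hyperbolic Anderson model, and Poisson statistics for the white-noise Anderson Hamiltonian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, at every fixed time, the fluctuations of spatial integrals of the renormalized wave equation with a white-noise potential in dimensions two and three. In dimension three the central limit theorem holds up to a finite time $T_c$, equal to the mass of the ground state of the cubic Schrödinger equation. For $t>T_c$ the fluctuations are stable with index $2T_c/t$. The proof also gives Poisson statistics and eigenfunction localization at the spectral edge of the white-noise Anderson Hamiltonian in dimensions two and three.

## 1. Introduction

The hyperbolic Anderson model with time-independent Gaussian noise $\xi$ is
$$\partial_t^2u=\Delta u+\xi u,\qquad u(0)=1,\quad \partial_tu(0)=0 .$$
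We study $S_R(t)=\int_{B_R}u(t,x)\,dx$ as the radius $R$ tends to infinity.

### Previous results

Following Huang, Nualart and Viitasaari [HNV], Balan and Yuan [BY] proved quantitative central limit theorems for the Skorohod solution in dimension $d\le2$. They cover white noise only for $d=1$, and note that their key estimate is unavailable for $d=2$. For three-dimensional white noise, Balan, Chen and Chen [BCC] found the time at which the Skorohod solution leaves $L^2$, and conjectured the corresponding times for higher moments. For noise that is white in time, Gaussian limits are known in all dimensions; see [Eb] and its references.

Stable limits are known for *parabolic* models when time and volume grow together. This was proved on the lattice in [BMR], and for one-dimensional white noise by Kim, Kim and Yi [KKY]. To my knowledge, no stable limit at a fixed time was known for an Anderson model with Gaussian noise.

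For white noise in $d=2,3$, the operator $\Delta+\xi$ is defined by renormalization [AC, La, GUZ, MvZ]. Its wave equation was studied in [GUZ, Za]. Its extreme eigenvalues in a large box were known only to leading order, by Chouk and van Zuijlen [CvZ] and Hsu and Labbé [HL]. Gumbel and Poisson limits were known for $d=1$ [Mc, DL] and conjectured for $d=2,3$ in [HL].

### Results

Let $d\in\{2,3\}$ and $b=4-d$. Let $\xi$ be white noise on $\mathbb R^d$, and $\xi_\varepsilon$ its mollification by an even, smooth, compactly supported kernel. Let $c_\varepsilon$ be the renormalization constants of (F1) below.

The **renormalized solution** $u$ is the limit of the classical solutions with potential $\xi_\varepsilon-c_\varepsilon$. A *cube* is always open and axis-parallel. On a cube $D$, let $H_D$ be the limit of $\Delta+\xi_\varepsilon-c_\varepsilon$ with Dirichlet conditions, with eigenvalues $\lambda_1(D)\ge\lambda_2(D)\ge\cdots$. Both limits are constructed in Section 2.

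Let $Q$ be the positive radial $H^1$ solution of $\Delta Q+Q^3=Q$ on $\mathbb R^d$. Put
$$q=\frac{Q}{\|Q\|_2},\qquad \mu=\int q,\qquad \rho=\tfrac12\|Q\|_4^4=\tfrac2b\|Q\|_2^2 .$$
Let $p(N)=\mathbb P\big(\lambda_1((0,1)^d)>N^2\big)$. For large $v$, define $N(v)$ by $v\,p(N(v))=1$. By Lemmas 4 and 5 this is well defined, and $N(v)^b\sim\rho^{-1}\log v$.

Let $\Gamma_1<\Gamma_2<\cdots$ be a unit-rate Poisson process on $(0,\infty)$. For $s>1/2$ set
$$\zeta(s)=\lim_{K\to\infty}\Big(\sum_{\Gamma_k\le K}\Gamma_k^{-s}-\ell_s(K)\Big),$$
where $\ell_s(K)=K^{1-s}/(1-s)$ for $s\ne1$, and $\ell_1(K)=1+\log K$. The variable $\zeta(s)$ is stable with index $1/s$ and totally skewed to the right. It also governs the random energy model [BKL].

Finally, let $X(t)=\int_{(0,1)^d}u(t,x)\,dx$ and $\tau(x)=\max(-1,\min(x,1))$. Let $d_{\rm Kol}(R,t)$ be the Kolmogorov distance between the standardized $S_R(t)$ and $\mathcal N(0,1)$.

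**Theorem 1.** *Let $d=3$ and $t>0$, and put*
$$T_c=\|Q\|_2^2\approx18.9,\qquad \alpha=2T_c/t=\rho/t .$$

**(a)** *The tail $\mathbb P(X(t)>x)$ is regularly varying with index $-\alpha$. The left tail is negligible in comparison.*

**(b)** *If $t<T_c$, then $\operatorname{Var}S_R(t)\sim\sigma_t^2|B_R|$ with $0<\sigma_t<\infty$, and*
$$d_{\rm Kol}(R,t)=\begin{cases}O(R^{-3/2}),& t<\frac23T_c,\\ R^{-3(T_c/t-1)+o(1)},&\frac23T_c\le t<T_c .\end{cases}$$
*The second line is both an upper and a lower bound.*

**(c)** *If $t=T_c$, then $(S_R(t)-\mathbb ES_R(t))/s_R\Rightarrow\mathcal N(0,1)$ for some $s_R=R^{3/2+o(1)}$.*

**(d)** *Put $N_R=N(|B_R|)$ and $a_R(t)=\frac12\mu^2N_R^{-3}e^{tN_R}=R^{3/\alpha+o(1)}$. Jointly for any finite set of times $t>T_c$,*
$$\frac{S_R(t)-m_R(t)}{a_R(t)}\Longrightarrow\zeta\Big(\frac t{2T_c}\Big).$$
*The centering is $m_R=\mathbb ES_R$ for $t<2T_c$, $m_R=|B_R|\,a_R\,\mathbb E\tau(X/a_R)$ for $t=2T_c$, and $m_R=0$ for $t>2T_c$.*

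*For $d=2$ there is no transition: for every $t>0$, $\operatorname{Var}S_R(t)\sim\sigma_t^2|B_R|$ with $0<\sigma_t<\infty$, and $d_{\rm Kol}(R,t)=O(R^{-1})$.*

**Theorem 2.** *Let $d\in\{2,3\}$ and $N=N(L^d)$. Let $(\lambda_k,\psi_k)$ be the normalized eigenpairs of $H_{(0,L)^d}$. There are random points $z_k$ such that, as $L\to\infty$,*
$$\big(\rho(\lambda_k^{b/2}-N^b),\ z_k/L\big)_{k\ge1}\Longrightarrow(-\log\Gamma_k,\ U_k)_{k\ge1}$$
*in finite-dimensional distributions. Here the $U_k$ are i.i.d. uniform on $(0,1)^d$ and independent of $(\Gamma_k)$. Moreover, for each $k$,*
$$\min_\pm\big\|\psi_k\pm N^{d/2}q(N(\cdot-z_k))\big\|_2\to0\quad\text{in probability.}$$

This proves the Poisson and Gumbel limits conjectured in [HL], with a quantile as centering, and the conjectured eigenfunction shape in $L^2$.

For comparison, let $u^\diamond=\sum_{n\ge0}u_n^\diamond$ be the chaos expansion of the Skorohod solution with white noise.

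**Theorem 3.** **(a)** *The spatial integral of $u^\diamond(t)$ satisfies the central limit theorem if $d=2$, or if $d=3$ and $t<2T_c$. The total variation error is $O(R^{-d/2})$ if $d=2$, or if $d=3$ and $t<\frac23T_c$.*

**(b)** *If $d=3$, $\beta\ge2$ and $t>2T_c/(\beta-1)$, then $\|\sum_{n\le M}u_n^\diamond(t,x)\|_{L^\beta(\Omega)}\to\infty$ as $M\to\infty$.*

Part (a) settles the case left open in [BY], and part (b) proves the conjecture of [BCC]. For $T_c<t<2T_c$, the two notions of solution therefore have different limit laws.

We do not compute the prefactor of $p(N)$. Consequently $N(v)$ is explicit only to leading order, and we do not decide whether the variance is finite at $t=T_c$.

### Method

Poisson and stable limits require tail ratios up to a factor $1+o(1)$, which large deviation estimates alone do not give. In dimension one this precision comes from the Riccati transform.

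We use convexity instead. The principal eigenvalue is a convex function of the noise, and renormalization only subtracts a constant. Ehrhard's inequality then allows us to differentiate the logarithmic tail asymptotics (Lemma 5).

The reduction of a spatial integral to principal eigenpairs follows the strategy of [BMR, KKY]. Gagliardo–Nirenberg optimizers and the spectral gap are also used in [KKY]. The comparison of large and small boxes goes back to [GK].

## 2. Preliminaries

We realize $\xi$ as the canonical variable on $\mathcal S'(\mathbb R^d)$, and write $\Phi$ for the standard normal distribution function. Besides Karamata's theorem and classical limit theorems for i.i.d. variables, we use four results.

**(F1) Renormalization** [MvZ]. There are constants $c_\varepsilon$ and $\nu\in(0,1)$ with the following property. For each cube $D$ there are random smooth functions $W_\varepsilon,V_\varepsilon$ with
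$$V_\varepsilon=e^{2W_\varepsilon}\big(\xi_\varepsilon-c_\varepsilon+|\nabla W_\varepsilon|^2+\Delta W_\varepsilon\big)\quad\text{on }D,$$
such that $(W_\varepsilon,V_\varepsilon)$ converges in probability to some $(W,V)$ in $C(\overline D)\times\mathcal C^{-1+\nu}(\mathbb R^d)$. This is the "construction assumption" of [MvZ], verified there for white noise and localized here to $D$.

**(F2) Gaussian inequalities** [Bo, Eh]. Suppose $\mathbb P(A)\ge\frac12$.

- The set $A+\{h:\|h\|_2\le y\}$ contains an event of probability at least $1-e^{-y^2/2}$ (isoperimetry).
- For $h\in L^2$, $\mathbb P(A+h)\ge\Phi(-\|h\|_2)$ (Cameron–Martin and Neyman–Pearson).

Also, if $F$ is a continuous convex function of a Gaussian vector in a separable Banach space, then $y\mapsto\Phi^{-1}(\mathbb P(F\le y))$ is concave (Ehrhard).

**(F3) Sharp Gagliardo–Nirenberg inequality** [We, Kw, Li]. For real $g\in H^1(\mathbb R^d)$,
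$$J(g):=\sqrt{2\rho}\,\|g\|_4^2-\|\nabla g\|_2^2\le\|g\|_2^2,$$
with equality at $q$. If $\|g_n\|_2\to1$ and $J(g_n)\to1$, then $\inf_{z,\pm}\|g_n\pm q(\cdot-z)\|_2\to0$. The function $q$ is smooth and decays exponentially.

**(F4) Berry–Esseen bound** [CS, Theorem 2.6]. Let $(\eta_j)$ be a finite, centered, $m$-dependent family indexed by a subset of $\mathbb Z^d$, whose sum has variance one. For $2<\beta\le3$, the Kolmogorov distance from the sum to $\mathcal N(0,1)$ is at most $C_{m,d}\sum_j\mathbb E|\eta_j|^\beta$.

By truncation, (F4) also yields the central limit theorem for stationary $m$-dependent fields with finite variance.

### The operator

For $v\in H_0^1(D)$ and $f=e^{W_\varepsilon}v$, integration by parts gives
$$\int\big(|\nabla f|^2-(\xi_\varepsilon-c_\varepsilon)f^2\big)=\int e^{2W_\varepsilon}|\nabla v|^2-\langle V_\varepsilon,v^2\rangle. \tag{1}$$
Interpolation between $L^1$ and $W^{1,1}$, and the Gagliardo–Nirenberg inequality, give
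$$|\langle V,v^2\rangle|\le C\|V\|_{\mathcal C^{-1+\nu}}\|v\|_2^{1+\nu}\|v\|_{H^1}^{1-\nu},\qquad \|v\|_4^2\le C\|v\|_2^{b/2}\|\nabla v\|_2^{d/2}. \tag{2}$$
Hence
$$\mathcal E(e^Wv)=\int e^{2W}|\nabla v|^2-\langle V,v^2\rangle$$
is a closed semibounded form on $e^WH_0^1(D)$. We let $-H_D$ be its operator, which has compact resolvent.

Fix a sequence $\varepsilon\to0$ and an event $\Omega_0$ of full probability on which (F1) holds pathwise for all the cubes $(-k,k)^d$. On $\Omega_0$, the right side of (1) converges in norm as a form on $H_0^1(D)$. It is uniformly coercive after adding $a\int e^{2W_\varepsilon}v^2$ with $a$ large.

Let $A_\varepsilon:H_0^1\to H^{-1}$ represent this coercive form. The regularized resolvent is $e^{W_\varepsilon}A_\varepsilon^{-1}e^{W_\varepsilon}$. Thus the regularized operators are uniformly bounded above and converge to $H_D$ in norm resolvent sense. We record four consequences.

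**(P1)** If $D'\subset D$, the form on $D'$ is the restriction of the form on $D$, since the same $(W_\varepsilon,V_\varepsilon)$ can be used for both. The construction is translation covariant. Also, $H_D$ depends only on $\xi|_D$. Indeed, it is measurable with respect to the noise in every neighbourhood of $\overline D$, and $\partial D$ is Lebesgue-null.

**(P2)** If $h\in L^2$ and $\omega,\omega+h\in\Omega_0$, then $\mathcal E^{\omega+h}(f)=\mathcal E^\omega(f)-\int hf^2$, with the same domain. To see this, use $W_\varepsilon(\omega)$ in (1) for both potentials. The extra term converges by (2), since $h_\varepsilon\to h$ in $L^2$.

**(P3)** We have $\mathcal E(|f|)=\mathcal E(f)$. For smooth $\chi$, passing to the limit in the classical identity gives
$$\mathcal E(\chi f)=\mathcal E(\chi^2f,f)+\int|\nabla\chi|^2f^2. \tag{3}$$

**(P4)** For each $\eta\in(0,\frac12)$ there are a constant $K$ and an event $A\subset\Omega_0$, with $\mathbb P(A)\ge\frac12$, on which the following holds. The form domain is $\theta H_0^1(D)$ for a continuous $\theta$ with $|\theta-1|\le\eta$, and
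$$\big|\mathcal E(\theta g)-\|\nabla g\|_2^2\big|\le\eta\|\nabla g\|_2^2+K\|g\|_2^2. \tag{4}$$

To prove (P4), let $\widetilde W$ be the first rational polynomial, in a fixed enumeration, for which $\theta=e^{W-\widetilde W}$ satisfies $|\theta^2-1|\le\eta/2$. Then
$$\mathcal E(\theta g)=\int\theta^2|\nabla g-g\nabla\widetilde W|^2-\langle V,e^{-2\widetilde W}g^2\rangle .$$
Young's inequality and (2) give (4) with a finite random constant. Take $K$ to be its median.

### The wave equation

Put $C_t(\lambda)=\cosh(t\sqrt\lambda)$, which equals $\cos(t\sqrt{-\lambda})$ for $\lambda<0$. Finite propagation speed for smooth potentials, together with the resolvent convergence, shows that the regularized solutions converge in probability in $L^2_{\rm loc}$. The limit satisfies
$$u(t)=C_t(H_D)1_D\quad\text{on }\{x\in D:\operatorname{dist}(x,\partial D)>t\}.$$

Write
$$\Lambda=\Lambda(D)=\sqrt{\lambda_1(D)^+},\qquad \Lambda'=\Lambda'(D)=\sqrt{\lambda_2(D)^+}.$$
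Let $\psi\ge0$ be a normalized principal eigenfunction, which exists by (P3). If $\Sigma\subset D$ is at distance more than $t$ from $\partial D$, the spectral theorem gives
$$\Big|\int_\Sigma u(t)\Big|\le|D|e^{t\Lambda},\qquad \Big|\int_\Sigma u(t)-C_t(\lambda_1)\int_\Sigma\psi\int_D\psi\Big|\le|D|e^{t\Lambda'}. \tag{5}$$

For $j\in\mathbb Z^d$, let $\square_j=j+(0,1)^d$ and $\Lambda_j=\Lambda(\square_j)$. The $\Lambda_j$ are i.i.d., with tail $p$.

## 3. A large eigenvalue in a fixed cube

Let $p_D(N)=\mathbb P(\Lambda(D)>N)$ and $\mathcal Q_N=\{N^{d/2}q(N(\cdot-z)):z\in\mathbb R^d\}$. Part (i) of the next lemma is due to [HL]. We include a proof because the same argument gives (ii) and (iii).

**Lemma 4.** *Fix a cube $D$, and let $N$ be large.*

*(i) $p_D(N)=\exp(-(\rho+o(1))N^b)$.*

*(ii) For each $\delta>0$ there is $\rho'>\rho$ such that the following holds outside an event of probability $e^{-\rho'N^b}$. Every $f$ with $\|f\|_2=1$ and $-\mathcal E(f)\ge N^2$ is within $L^2$-distance $\delta$ of $\mathcal Q_N\cup(-\mathcal Q_N)$.*

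*(iii) There are $\kappa\in(0,1)$ and $\rho_1>\rho$, depending only on $d$, such that $\mathbb P(\Lambda'>\kappa N)\le e^{-\rho_1N^b}$.*

*Proof.* Fix $\rho'>0$ and $\eta$, and take $A,K$ from (P4). By isoperimetry, outside an event of probability $e^{-\rho'N^b}$ we have $\xi=\omega+h$, with $\omega\in A$ and $\|h\|_2^2\le2\rho'N^b$.

Suppose $f=\theta g$ has norm one and $-\mathcal E^\xi(f)\ge N^2$. By (P2) and (4),
$$N^2\le(1+\eta)^2\|h\|_2\|g\|_4^2-(1-\eta)\|\nabla g\|_2^2+4K .$$
For large $N$, the function $\tilde g=N^{-d/2}g(\cdot/N)$ therefore satisfies
$$(1+\eta)^2\sqrt{2\rho'}\,\|\tilde g\|_4^2-(1-\eta)\|\nabla\tilde g\|_2^2\ge1-\eta,\qquad \tfrac1{1+\eta}\le\|\tilde g\|_2\le\tfrac1{1-\eta}. \tag{6}$$

If $\rho'<\rho$, choose $\eta$ so that $c=(1+\eta)^2\sqrt{\rho'/\rho}<(1-\eta)^3$. Then (6) gives $1-\eta\le cJ(\tilde g)\le c(1-\eta)^{-2}$, a contradiction. This proves the upper bound in (i).

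As $(\eta,\rho')\to(0,\rho)$, functions satisfying (6) have bounded gradients, by (2) and $d/2<2$. They therefore form a maximizing sequence in (F3). Since $\|f-g\|_2\le2\eta$, choosing $\eta$ and $\rho'-\rho>0$ small proves (ii).

For the lower bound in (i), let $\rho'>\rho$. Approximating $q$, choose $\eta$ and $g\in C_c^\infty$ with $\|g\|_2=1$ and
$$(1-\eta)^2\sqrt{2\rho'}\,\|g\|_4^2-(1+\eta)\|\nabla g\|_2^2>(1+\eta)^2 .$$
Fix $z\in D$, and put
$$g_N=N^{d/2}g(N(\cdot-z)),\qquad h=\sqrt{2\rho'N^b}\;g_N^2/\|g_N\|_4^2 .$$
Testing with $\theta g_N$ shows that $\lambda_1>N^2$ on $(A+h)\cap\Omega_0$ for large $N$. By (F2), this event has probability at least $\Phi(-\sqrt{2\rho'N^b})$.

For (iii), apply (ii) with $\delta=\frac12$. Suppose $\lambda_2\ge N^2$ outside the exceptional event. Then the unit circle spanned by the first two eigenfunctions is covered by the closed $\frac12$-neighbourhoods of $\mathcal Q_N$ and $-\mathcal Q_N$. These are disjoint, because $q\ge0$ implies $\operatorname{dist}(\mathcal Q_N,-\mathcal Q_N)\ge\sqrt2$. They are also exchanged by $f\mapsto-f$. This contradicts the connectedness of the circle.

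Hence $\mathbb P(\Lambda'>N)\le e^{-\rho'N^b}$. Choose $\kappa<1$ with $\rho_1=\kappa^b\rho'>\rho$. ∎

The next lemma upgrades the logarithmic estimate to an exact ratio limit.

**Lemma 5.** *For large $N$, the function $p_D$ is continuous and strictly decreasing. If $N,N'\to\infty$ and $N'^b-N^b\to s\in\mathbb R$, then*
$$p_D(N')/p_D(N)\to e^{-\rho s}.$$

*Proof.* The regularized principal eigenvalue is
$$\sup_{f\in H_0^1(D),\ \|f\|_2=1}\Big\{\int\xi_\varepsilon f^2-\|\nabla f\|_2^2\Big\}-c_\varepsilon .$$
This is a continuous convex function of $\xi_\varepsilon\in C(\overline D)$, so Ehrhard's inequality applies to it.

Let $G(y)=\Phi^{-1}(\mathbb P(\lambda_1(D)\le y))$. By Lemma 4(i), $G$ is finite on some half-line $(y_0,\infty)$. The concavity inequality passes to the limit at continuity points of $G$, and then to all points by right-continuity. So $G$ is concave on this half-line, and hence locally Lipschitz.

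Lemma 4(i) also gives $G(y)\sim\sqrt{2\rho}\,y^{b/4}$. For $c>1$, concavity bounds both one-sided derivatives:
$$\frac{G(cy)-G(y)}{(c-1)y}\le G'(y)\le\frac{G(y)-G(y/c)}{(1-1/c)y}.$$
Letting $y\to\infty$ and then $c\downarrow1$ gives $G'(y)\sim\frac b4\sqrt{2\rho}\,y^{b/4-1}$.

Since $\Phi'(x)/(1-\Phi(x))\sim x$, at points of differentiability we obtain
$$-\frac d{dy}\log\mathbb P(\lambda_1(D)>y)\sim G(y)G'(y)\sim\frac d{dy}\big(\rho y^{b/2}\big).$$
Integrate from $N^2$ to $N'^2$. ∎

**Lemma 6.** *Suppose $\gamma=\lambda_1-\lambda_2>0$, and let $\bar x=\int x\psi^2$. Then*
$$\int|x-\bar x|^4\psi^2\le21\gamma^{-2},\qquad\|\psi\|_1\le C\gamma^{-d/4}.$$

*Proof.* By (3),
$$\mathcal E(\chi\psi)+\lambda_1\|\chi\psi\|_2^2=\int|\nabla\chi|^2\psi^2. \tag{7}$$
If $\int\chi\psi^2=0$, the left side is at least $\gamma\int\chi^2\psi^2$. So the probability measure $\psi^2dx$ satisfies a Poincaré inequality with constant $1/\gamma$.

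Apply it to the coordinate functions and then to $|x-\bar x|^2$. The second moment is at most $d/\gamma$, and the fourth is at most $(d^2+4d)/\gamma^2$. The $L^1$ bound follows from
$$\|f\|_1\le C\|f\|_2^{1-d/4}\,\big\||x-\bar x|^2f\big\|_2^{d/4}. \tag{8}$$
To prove (8), apply Cauchy–Schwarz inside and outside a ball centered at $\bar x$, and optimize the radius. ∎

**Lemma 7.** *For each cube $D$, $p_D(N)\sim|D|\,p(N)$.*

*Proof.* Write $p_\ell$ for the tail in a cube of side $\ell$, and let $D$ have side $M$. Monotonicity in the domain and independence give
$$p_M\ge(1-o(1))\lfloor M/\ell\rfloor^dp_\ell .$$

For a reverse bound, fix $0<\delta<\ell$. Cover $D$ by $\lceil M/(\ell-\delta)\rceil^d$ closed cubes of side $\ell-\delta$, and enlarge each concentrically to side $\ell$. One enlarged cube $D'$ contains the ball $B(\bar x,\delta/2)$.

On $\{\Lambda>N,\ \Lambda'\le\kappa N\}$ we have $\gamma\ge(1-\kappa^2)N^2$. By Lemma 6, the mass of $\psi^2$ outside $B(\bar x,\delta/4)$ is then $O(N^{-4})$. In (7), take $\chi$ equal to one on that ball and supported in $B(\bar x,\delta/2)$. This gives $\lambda_1(D')>N^2-C_\delta N^{-4}$. By Lemmas 4(iii) and 5,
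$$p_M\le(1+o(1))\lceil M/(\ell-\delta)\rceil^dp_\ell .$$

For any two side lengths $\ell,\ell'$, it follows that
$$\limsup_{N\to\infty}\frac{p_{\ell'}(N)}{p_\ell(N)}\le\frac{\lceil M/(\ell-\delta)\rceil^d}{\lfloor M/\ell'\rfloor^d}.$$
Let $M\to\infty$ and $\delta\to0$, and then exchange $\ell$ and $\ell'$. ∎

**Lemma 8.** *Let $D$ be a cube with integer vertices. Let $j^*$ maximize $\Lambda_j$ among the unit cubes $\square_j\subset D$. Under $\mathbb P(\,\cdot\mid\Lambda>N)$, as $N\to\infty$:*

*(i) The variables $\Lambda^b-N^b$ are tight. With probability tending to one, $\Lambda_j\le\Lambda'\le\kappa N$ for all $\square_j\subset D$ with $j\ne j^*$.*

*(ii) In probability,*
$$\Lambda^b-\Lambda_{j^*}^b\to0,\qquad N^{d/2}\int_{D\setminus\square_{j^*}}\psi\to0,\qquad N^{d/2}\int_D\psi\to\mu .$$

*Proof.* Part (i) follows from Lemma 5, the min–max principle and Lemma 4(iii). In particular, we may assume $\gamma\ge(1-\kappa^2)N^2$.

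We have $\Lambda_{j^*}\le\Lambda$. By independence and Lemma 7, these two variables have equivalent tails. Hence
$$\mathbb P(\Lambda_{j^*}\le M<\Lambda)=o(p(M)).$$
Apply this at the finitely many levels $M^b=N^b+k\delta$, $0\le k\le K/\delta$. Together with tightness, it gives the first limit.

Let $\varphi$ be the normalized principal eigenfunction of $\square_{j^*}$. Then
$$\lambda_1(\square_{j^*})=-\mathcal E(\varphi)\le\lambda_1-\gamma\big(1-\langle\varphi,\psi\rangle^2\big).$$
Therefore $\int_{D\setminus\square_{j^*}}\psi^2\le1-\langle\varphi,\psi\rangle^2\to0$. Lemma 6 and (8) give the second limit.

By Lemma 4(ii) and $\psi\ge0$, there is $q_N\in\mathcal Q_N$, with center $z$, such that $\|\psi-q_N\|_2\to0$. Lemma 6 forces $N|z-\bar x|$ to stay bounded. So $\||x-\bar x|^2(\psi-q_N)\|_2\le CN^{-2}$ with probability tending to one. By (8), $N^{d/2}\|\psi-q_N\|_1\to0$, which gives the third limit. ∎

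## 4. Proof of Theorem 2

Let $D=(0,L)^d$, $N=N(L^d)$ and $N_s=(N^b+s)^{1/b}$. Let $\Lambda_{(1)}\ge\Lambda_{(2)}\ge\cdots$ be the ordered values of $\Lambda_j$ for $\square_j\subset D$.

By Lemma 5, $L^dp(N_s)\to e^{-\rho s}$. Since the $\Lambda_j$ are i.i.d.,
$$\big(\rho(\Lambda_{(k)}^b-N^b)\big)_k\Longrightarrow(-\log\Gamma_k)_k. \tag{9}$$
The rescaled positions of the corresponding cubes are asymptotically i.i.d. uniform, and independent of the values.

**Eigenvalues.** Fix $s$, and put
$$n^-=\#\{k:\Lambda_{(k)}>N_s\},\qquad n=\#\{k:\lambda_k>N_s^2\}.$$
By min–max, $n^-\le n$.

Fix $\delta\in(0,\frac12)$ and $\ell>0$. Let $D^i$ be the cube of side $\ell$ centered at $(1-\delta)\ell i$, for $i\in\mathbb Z^d$. Choose $\chi_i\in C_c^\infty(D^i)$ with
$$\sum_i\chi_i^2=1,\qquad\sum_i|\nabla\chi_i|^2\le\eta:=C_\delta\ell^{-2}.$$
Below we keep only those $i$ for which $D^i$ meets $D$. By (3),
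$$-\mathcal E(f)\le-\sum_i\mathcal E(\chi_if)+\eta\|f\|_2^2 .$$

Let $\mathcal G$ be the event that $\Lambda'(D^i)\le\kappa N$ for all $i$. Since $L^d=e^{(\rho+o(1))N^b}$, Lemma 4(iii) gives $\mathbb P(\mathcal G)\to1$.

Let $n^+$ count the indices with $\lambda_1(D^i)>N_s^2-\eta$. Suppose that, for each such index, $\chi_if$ is orthogonal to the principal eigenfunction of $D^i$. On $\mathcal G$, for large $L$, this implies $-\mathcal E(f)\le N_s^2\|f\|_2^2$. Hence $n\le n^+$ on $\mathcal G$, and
$$\mathbb P(n\ne n^-)\le\mathbb P(\mathcal G^c)+\mathbb En^+-\mathbb E[n^-;\mathcal G].$$

Lemmas 5 and 7 give $\limsup\mathbb En^+\le(1-\delta)^{-d}e^{-\rho(s-\eta)}$. The binomial variable $n^-$ is bounded in $L^2$, so $\mathbb E[n^-;\mathcal G]\to e^{-\rho s}$. Letting $\ell\to\infty$ and then $\delta\to0$ shows that $\mathbb P(n\ne n^-)\to0$.

Applying this on a fine finite grid of values of $s$ yields, for each $k$,
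$$\lambda_k^{b/2}-\Lambda_{(k)}^b\to0\quad\text{in probability.} \tag{10}$$

**Eigenfunctions.** Let $\varphi_k$ be the principal eigenfunction of the cube carrying $\Lambda_{(k)}$. Let $P_k$ and $P_k'$ be the orthogonal projections onto the spans of $\psi_1,\dots,\psi_k$ and of $\varphi_1,\dots,\varphi_k$.

Put $w_i=\|P_k'\psi_i\|_2^2$, so that $0\le w_i\le1$ and $\sum_iw_i=k$. On the event $\Lambda_{(k)}>0$,
$$\sum_{i\le k}\Lambda_{(i)}^2=\sum_iw_i\lambda_i\le\sum_{i\le k}\lambda_i-(\lambda_k-\lambda_{k+1})\sum_{i>k}w_i .$$
By (9) and (10), $\lambda_i-\Lambda_{(i)}^2=o_{\mathbb P}(N^{2-b})$, while $N^{b-2}(\lambda_k-\lambda_{k+1})$ has a strictly positive limit in law. Therefore
$$\|P_k-P_k'\|_{\rm HS}^2=2\sum_{i>k}w_i\to0 .$$
Using this for $k$ and $k-1$ gives $\min_\pm\|\psi_k\pm\varphi_k\|_2\to0$.

Finally, fix $s$ and $\delta$, and apply Lemma 4(ii) with a union bound. With probability tending to one, every unit cube with $\Lambda_j>N_s$ has its principal eigenfunction within $\delta$ of $\mathcal Q_{N_s}$. Since $N_s/N\to1$ and $s$ is arbitrary, $\operatorname{dist}(\varphi_k,\mathcal Q_N)\to0$ in probability. The center $z_k$ of an approximating profile lies within $o(1)$ of the cube supporting $\varphi_k$. ∎

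## 5. The tail of the wave

Fix $t>0$ and an integer $r>t$. Put
$$D_j=j+(-r,r+1)^d,\qquad X_j=\int_{\square_j}u(t).$$
Then $X_j$ depends only on $\xi|_{D_j}$.

For the rest of this section, $d=3$. Define $\phi(N)=\frac12\mu^2N^{-3}e^{tN}$ for $N\ge3/t$, and $\phi(N)=\phi(3/t)$ for smaller $N$. Set
$$Y_j=\phi(\Lambda_j),\qquad Z_j=X_j-Y_j .$$
The $Y_j$ are positive and i.i.d. For large $N$ we have $\mathbb P(Y_0>\phi(N))=p(N)$, and $\phi(N+s)/\phi(N)\to e^{ts}$. By Lemma 5, the tail of $Y_0$ is regularly varying with index $-\rho/t=-\alpha$.

**Proposition 9.** *As $x\to\infty$, $\ \mathbb P(|Z_0|>x)=o(\mathbb P(Y_0>x))$.*

*Proof.* Write $x=\phi(N)$ and take $D=D_0$. By Lemma 4(iii), we may discard the event $\Lambda'>\kappa N$. Fix $\kappa'\in(\kappa,1)$.

If $\Lambda\le\kappa'N$, then (5) gives $|Z_0|\le Ce^{t\kappa'N}<x$.

If $\Lambda>\kappa'N$, then $\gamma\ge c\Lambda^2$, so Lemma 6 gives $\|\psi\|_1^2\le C\Lambda^{-3}$. By (5) and $\Lambda_0\le\Lambda$, we get $|Z_0|\le C\phi(\Lambda)$.

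Thus $|Z_0|>x$ forces $\Lambda>M:=N-s_0$, for a constant $s_0$. By Lemmas 5 and 7, this event has probability $O(p(N))$. Conditionally on it, (5) and Lemma 8 show that both $X_0$ and $Y_0$ equal
$$\phi(\Lambda)1_{\{j^*=0\}}+o_{\mathbb P}(\phi(M)).$$
So the conditional probability of $|Z_0|>x$ tends to zero. ∎

Theorem 1(a) follows from Proposition 9 and the regular variation of the tail of $Y_0$.

## 6. Proof of the limit theorems

Write $S_R=\sum_jX_j^R$, where $X_j^R=\int_{\square_j\cap B_R}u(t)$. This field is $2r$-dependent. Let $\mathcal I_R=\{j:\square_j\subset B_R\}$ and $n=|\mathcal I_R|\sim|B_R|$. There are $O(R^{d-1})$ other nonzero terms, which we call boundary terms.

By (5) and Lemma 4(i), the $X_j^R$ are uniformly bounded in $L^\beta$. This holds for every $\beta$ if $d=2$, and for every $\beta<\alpha$ if $d=3$.

### The Gaussian phase

Assume that $d=2$, or that $d=3$ and $\alpha>2$. Finite dependence gives
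$$\operatorname{Var}S_R/|B_R|\to\sigma_t^2=\sum_j\operatorname{Cov}(X_0,X_j).$$

**The variance is positive.** Put $\widehat X_j=\int_{D_j}u(t)$. If $D_j\subset B_R$, then $S_R-\widehat X_j$ is independent of $\Lambda_j$.

Take $D=(-2r,2r+1)^d$. The event $\{\Lambda_0>N\}$ is contained in $\{\Lambda>N\}$, and its conditional probability tends to $1/|D|$. So the conclusions of Lemma 8 also hold given $\Lambda_0>N$, with $j^*=0$. By (5),
$$\mathbb P\Big(\widehat X_0\ge\tfrac14\mu^2N^{-d}e^{tN}\ \Big|\ \Lambda_0>N\Big)\to1. \tag{11}$$

Since $\psi\ge0$ and $C_t\ge-1$, (5) also gives $\widehat X_0\ge-Ce^{t\Lambda'}$ almost surely. By Lemma 4(iii),
$$\mathbb E[e^{t\Lambda'};\Lambda_0>N]\le e^{t\kappa N}p(N)+\sum_{k\ge0}e^{t\kappa(N+k+1)-\rho_1(N+k)^b}\le Ce^{t\kappa N}p(N).$$
For $d=3$, the last step uses $t<\rho$.

Consequently $\mathbb E[\widehat X_0\mid\Lambda_0>N]\to\infty$. So $\mathbb E[\widehat X_0\mid\Lambda_0]$ has variance $v>0$. Centered functions of distinct $\Lambda_j$ are orthogonal, and Bessel's inequality gives
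$$\operatorname{Var}S_R\ge\sum_{j:\,D_j\subset B_R}\operatorname{Var}\mathbb E[S_R\mid\Lambda_j]=(1+o(1))\,v\,|B_R| .$$

**Upper bounds on the rate.** By (F4), $d_{\rm Kol}\le CR^{d-d\beta/2}$ for each admissible $\beta\in(2,3]$. Take $\beta=3$ when possible, and otherwise let $\beta\uparrow\alpha$.

**Lower bound on the rate.** Let $d=3$, $\delta>0$ and $x=R^{3/2+\delta}$. Choose $N$ large with $\frac14\mu^2N^{-3}e^{tN}=3x$. Then $p(N)=x^{-\alpha+o(1)}$ and $R^3p(N)\to0$.

For $D_j\subset B_R$, apply (11) to $\widehat X_j$, and Chebyshev's inequality to $S_R-\widehat X_j$. Uniformly in such $j$,
$$\mathbb P(S_R-\mathbb ES_R>x\mid\Lambda_j>N)\to1 .$$
The events $\{\Lambda_j>N\}$ are independent, so Bonferroni's inequality gives
$$\mathbb P(S_R-\mathbb ES_R>x)\ge(1-o(1))|B_R|\,p(N)=R^{3-(3/2+\delta)\alpha+o(1)}.$$
The corresponding Gaussian tail is smaller than every power of $R$. Letting $\delta\downarrow0$ gives $d_{\rm Kol}\ge R^{3-3\alpha/2-o(1)}$.

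This proves Theorem 1(b) and the two-dimensional statement.

### The critical and stable phases

Now let $d=3$ and $\alpha\le2$.

**Boundary terms.** Choose $\beta\in(2\alpha/3,\alpha)$, with $\beta>1$ if $\alpha>1$. The sum of the boundary terms, centered when $\alpha>1$, is $O_{\mathbb P}(R^{2/\beta})$. For $\beta\le1$ this follows from subadditivity of $|x|^\beta$. For $\beta>1$, apply the von Bahr–Esseen inequality to each residue class modulo $2r+1$. Since $2/\beta<3/\alpha$, these terms are negligible.

**The case $\mathbb EY_0^2<\infty$.** Here $\alpha=2$, and $\mathbb EX_0^2<\infty$ by Proposition 9. The central limit theorem for finitely dependent fields applies to $\sum_{\mathcal I_R}X_j$, and so does the positivity argument above. Thus (c) holds with $s_R=\sigma_t|B_R|^{1/2}$.

**Reduction to i.i.d. sums when $\mathbb EY_0^2=\infty$.** If $\alpha<2$, put $a=a_R=\phi(N_R)$. If $\alpha=2$, define $a=s_R$ by $n\,\mathbb E\tau(Y_0/a)^2=1$. In that case $\mathbb E[(Y_0\wedge a)^2]$ is slowly varying in $a$, so $s_R=R^{3/2+o(1)}$.

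In both cases $n\,\mathbb E\tau(Y_0/a)^2=O(1)$, by Karamata's theorem. Proposition 9 and $\mathbb EY_0^2=\infty$ then give
$$n\,\mathbb E\tau(Z_0/a)^2=\frac{2n}{a^2}\int_0^ax\,\mathbb P(|Z_0|>x)\,dx\to0 .$$
So with probability tending to one, no $|Z_j|$ with $j\in\mathcal I_R$ exceeds $a$. By finite dependence, the variance of $\sum_{\mathcal I_R}\tau(Z_j/a)$ also tends to zero. Hence
$$\frac1a\sum_{j\in\mathcal I_R}Z_j-n\,\mathbb E\tau(Z_0/a)\to0\quad\text{in probability.}$$

We now match the centerings, using Proposition 9 and Karamata's theorem.

- If $\alpha>1$, then $n|\mathbb EZ_0/a-\mathbb E\tau(Z_0/a)|\le\frac na\int_a^\infty\mathbb P(|Z_0|>x)\,dx\to0$.
- If $\alpha<1$, then $n\,\mathbb E|\tau(Z_0/a)|=\frac na\int_0^a\mathbb P(|Z_0|>x)\,dx\to0$.
- If $\alpha=1$, note that for $y\ge0$ and $\delta<\frac12$,
$$|\tau(y+z)-\tau(y)-\tau(z)|\le3\cdot1_{\{|z|>\delta\}}+2\delta\,1_{\{y>1/2\}} .$$
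It follows that $n\,\mathbb E[\tau(X_0/a)-\tau(Y_0/a)-\tau(Z_0/a)]\to0$. Replacing $n$ by $|B_R|$ changes $m_R$ by at most $R^{2+o(1)}=o(a)$.

Take $m_R=\mathbb ES_R$ also when $\alpha=2$. We have shown that
$$\frac{S_R-m_R}a=\frac1a\sum_{j\in\mathcal I_R}Y_j-m_R'+o_{\mathbb P}(1), \tag{12}$$
where $m_R'$ is $n\mathbb EY_0/a$, $\ n\mathbb E\tau(Y_0/a)$ or $0$, according as $\alpha>1$, $\alpha=1$ or $\alpha<1$.

**The limit.** If $\alpha=2$, the truncated second moment of $Y_0$ is slowly varying. So $Y_0$ is in the domain of attraction of the normal law, and (12) proves (c).

If $\alpha<2$, put $s=1/\alpha$ and fix $K>1$. Split the sum in (12) according to whether $\Lambda_j>N_R-\rho^{-1}\log K$. This splitting does not depend on $t$.

The convergence (9) holds equally for the index set $\mathcal I_R$, with $N=N_R$. So the normalized sum of the terms above the threshold converges, jointly in $t$, to $\sum_{\Gamma_k\le K}\Gamma_k^{-s}$.

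By Karamata's theorem, the normalized sum of the remaining terms has limiting variance at most $K^{1-2s}/(2s-1)$. Its mean minus $m_R'$ converges to $-\ell_s(K)$. Letting $K\to\infty$ proves (d), and completes the proof of Theorem 1. ∎

## 7. Proof of Theorem 3

By [BCC], the chaos series converges in $L^2$ for all $t$ when $d=2$. When $d=3$ and $\beta\ge2$, it converges in $L^\beta$ for
$$t<T_\beta:=\frac{\sqrt2}{(\beta-1)\sqrt{\mathcal M}},\qquad\mathcal M=\sup_{\|g\|_2=1}\Big\{\|g\|_4^2-\tfrac12\|\nabla g\|_2^2\Big\}.$$
Their conjecture is that $T_\beta$ is sharp. Rescaling (F3) gives $\mathcal M=2/\rho^2$, so $T_\beta=2T_c/(\beta-1)$.

**(a)** The kernel of $u_n^\diamond(t,x)$ is supported in $\overline B(x,t)^n$. So the integrals $F_j$ of $u^\diamond(t)-1$ over $\square_j\cap B_R$ form a finitely dependent, square-integrable field. The first kernel has integral $t^2/2$, so the first chaos alone gives $\operatorname{Var}F\ge cR^d$ for $F=\sum_jF_j$. The boundary terms have total variance $O(R^{d-1})$, and the central limit theorem follows.

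By scaling, $\|u_n^\diamond(t,x)\|_2=t^{bn/2}\|u_n^\diamond(1,x)\|_2$. If $d=2$, or if $d=3$ and $3t<T_2$, it follows that
$$\sum_n\sqrt n\,3^{n/2}\|u_n^\diamond(t,x)\|_2<\infty .$$

Let $\mathsf D$ be the Malliavin derivative and $\mathsf L$ the Ornstein–Uhlenbeck generator. By hypercontractivity, $\mathsf DF_j$ and $\mathsf D\mathsf L^{-1}F_j$ are uniformly bounded in $L^4(\Omega;L^2(\mathbb R^d))$. They are supported in $D_j$ and depend only on $\xi|_{D_j}$.

Thus $\Theta=\langle\mathsf DF,-\mathsf D\mathsf L^{-1}F\rangle$ is a sum of $O(R^d)$ finitely dependent terms that are bounded in $L^2$. Hence $\operatorname{Var}\Theta=O(R^d)$. The Malliavin–Stein bound [NP] states that the total variation error is at most $2\sqrt{\operatorname{Var}\Theta}/\operatorname{Var}F$, which is $O(R^{-d/2})$.

**(b)** We test against a Cameron–Martin density, a standard device for moment lower bounds. Let $Q_N=Q(N\cdot)$ and $h=N^2Q_N^2$. Then
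$$\|h\|_2^2=2\rho N,\qquad(\Delta+h)Q_N=N^2Q_N .$$
The variable $E_h=\exp(\xi(h)-\|h\|_2^2/2)$ has $L^{\beta/(\beta-1)}$-norm $e^{\rho N/(\beta-1)}$.

The quantities $w_n(t,x)=\mathbb E[u_n^\diamond(t,x)E_h]$ are the terms of the Duhamel series for the solution $w$ of $\partial_t^2w=(\Delta+h)w$ with data $(1,0)$. They are nonnegative, because $h$ and the three-dimensional wave kernel are nonnegative. Testing this equation against $Q_N$ gives
$$\int w(t)\,Q_N=\cosh(tN)\int Q_N .$$

Apply Hölder's inequality to $\sum_{n\le M}w_n(t,x)$, use stationarity, and integrate against $Q_N$. Monotone convergence gives
$$\liminf_{M\to\infty}\Big\|\sum_{n\le M}u_n^\diamond(t,0)\Big\|_{L^\beta(\Omega)}\ge\cosh(tN)\,e^{-\rho N/(\beta-1)}.$$
For $t>\rho/(\beta-1)$, the right side tends to infinity with $N$. ∎
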